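\documentclass{amsart}
\usepackage{amssymb,esint}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lm}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{coro}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{oss}[teo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\He}{\mathbb{H}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dv}{\operatorname{div}_H}

\title[Systems in the first Heisenberg group]{Everywhere regularity for\\ nonlinear elliptic systems\\ in the first Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Weak solutions of monotone systems with $p$-growth in the first Heisenberg group have H\"older continuous horizontal gradient. This holds for every $1<p<\infty$, with no singular set and no radial or diagonal structure. In particular, vector-valued minimizers of smooth uniformly convex integrals are smooth. The same statement is false in $\R^3$, in $\R^4$ and in all the higher Heisenberg groups.
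\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}

Let $F$ be a smooth uniformly convex function with bounded Hessian. The vectorial form of Hilbert's nineteenth problem asks whether minimizers of
\[
\int F(\nabla u)\,dx,\qquad u:\Omega\subset\R^n\to\R^N,
\]
are smooth. They are when $n=2$, by a theorem of Morrey \cite{Mo}. They need not be $C^1$ when $n\ge 3$, by the examples of Ne\v{c}as \cite{Ne}, \v{S}ver\'ak and Yan \cite{SY}, and Mooney and Savin \cite{MS}. In those dimensions one either accepts a singular set or imposes a special structure, as in Uhlenbeck's theorem \cite{Uh}.

This paper answers the same question in the first Heisenberg group $\He^1$. This is $\R^3$, with points $x=(z,t)=(x_1,x_2,t)$, equipped with the vector fields
\[
X_1=\partial_{x_1}-\frac{x_2}{2}\,\partial_t,\qquad X_2=\partial_{x_2}+\frac{x_1}{2}\,\partial_t,\qquad T=[X_1,X_2]=\partial_t.
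\]
For an open set $\Omega\subset\He^1$ and $u:\Omega\to\R^N$, the {\it horizontal gradient} is $Xu=(X_1u,X_2u)\in\R^{2N}$. The space $HW^{1,p}$ consists of the maps $u\in L^p$ with $Xu\in L^p$. We study distributional solutions $u\in HW^{1,p}_\loc(\Omega;\R^N)$ of
\begin{equation}\label{system}
-\dv A(x,Xu)=f,\qquad\mbox{where } \dv S=X_1S_1+X_2S_2.
\end{equation}
We fix $1<p<\infty$, $0\le\mu\le1$, $\Lambda\ge1$ and $0<\beta\le 1$. For all $x,y\in\Omega$ and $\xi\ne\zeta$ in $\R^{2N}$, we assume
\begin{align}
\big(A(x,\xi)-A(x,\zeta)\big)\cdot(\xi-\zeta)&\ge \Lambda^{-1}(\mu+|\xi|+|\zeta|)^{p-2}\,|\xi-\zeta|^2,\label{A1}\\
|A(x,\xi)-A(x,\zeta)|&\le\Lambda\,(\mu+|\xi|+|\zeta|)^{p-2}\,|\xi-\zeta|,\label{A2}\\
|A(x,\xi)-A(y,\xi)|&\le \Lambda\,d(x,y)^\beta\,(1+|\xi|)^{p-1}.\label{A3}
\end{align}
The distance $d$ and its balls $B_r(x_0)$ are defined in Section \ref{sec:prel}.

The group $\He^1$ has topological dimension $3$ and homogeneous dimension $4$. Both numbers lie in the range of the Euclidean counterexamples, and the existing theory for \eqref{system}, which starts with Capogna and Garofalo \cite{CG}, allows for a singular set. As far as we know, it has remained open whether this set can be nonempty in $\He^1$.

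\subsection{Main result}

The singular set is always empty.

\begin{teo}\label{teo:main}
Let $N\ge1$ and $1<p<\infty$. Assume \eqref{A1}--\eqref{A3}, and let $f\in L^q_\loc(\Omega;\R^N)$ with $q>4$. There exists $\alpha=\alpha(N,p,\Lambda,\beta,q)>0$ such that every solution $u\in HW^{1,p}_\loc(\Omega;\R^N)$ of \eqref{system} satisfies
\[
Xu\in C^{0,\alpha}_\loc(\Omega).
\]
For $\Omega'\Subset\Omega''\Subset\Omega$, the norm $\|Xu\|_{C^{0,\alpha}(\Omega')}$ is bounded in terms of the same parameters, the two sets, $\|Xu\|_{L^p(\Omega'')}$ and $\|f\|_{L^q(\Omega'')}$.
\end{teo}

\begin{coro}\label{coro:smooth}
If in addition $\mu>0$ and $A$, $f$ are smooth, then $u\in C^\infty(\Omega)$. In particular, local minimizers of $\int F(Xu)\,dx$ are smooth whenever $F\in C^\infty(\R^{2N})$ and $\Lambda^{-1}\,\mathrm{Id}\le D^2F\le\Lambda\,\mathrm{Id}$.
\end{coro}

Both statements come from two estimates for autonomous systems. Writing $(V)_E$ for the mean of $V$ on $E$, we set
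\begin{equation}\label{excess}
\Phi(x_0,r)=\fint_{B_r(x_0)}|V-(V)_{B_r(x_0)}|^2\,dx,\qquad \T(x_0,r)=\int_{B_r(x_0)}|TV|^2\,dx.
\end{equation}

\begin{teo}\label{teo:auto}
Let $A=A(\xi)$ satisfy \eqref{A1} and \eqref{A2}. Let $u\in HW^{1,p}_\loc(\Omega;\R^N)$ solve $\dv A(Xu)=0$, and set $V=(\mu+|Xu|)^{\frac{p-2}{2}}Xu$. Then $V$ belongs to the Euclidean space $W^{1,2}_\loc(\Omega)$. Moreover, there are $C,\alpha_0>0$, depending on $N,p,\Lambda$ only, such that for $B_r(x_0)\Subset\Omega$ and $0<\rho\le r$,
\begin{gather}
\frac1{r^2}\int_{B_{r/40}(x_0)}|XV|^2\,dx+\T(x_0,r/40)\le C\,\Phi(x_0,r),\label{energy}\\
\Phi(x_0,\rho)\le C\left(\frac\rho r\right)^{2\alpha_0}\Phi(x_0,r).\label{decay}
\end{gather}
\end{teo}

\begin{oss}[Higher Heisenberg groups]
The corollary holds in $\He^n$ {\it if and only if} $n=1$. Indeed, let $u_0$ be a singular minimizer on a ball of $\R^3$ for an integrand $F_0$ as in \cite{SY}, and let $n\ge2$. On maps which do not depend on $t$, the horizontal derivatives are the ordinary ones. Hence $u_0(x_1,x_2,x_3)$ solves the Euler--Lagrange system of $F_0(\xi_1,\xi_2,\xi_3)+\sum_{i=4}^{2n}|\xi_i|^2$ in $\He^n$.
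\end{oss}

\begin{oss}[Contact manifolds]
By Darboux's theorem, a three-dimensional contact sub-Riemannian manifold is locally $\He^1$ with a smooth variable horizontal metric. Since $A$ may depend on $x$, Theorem \ref{teo:main} applies on all these manifolds.
\end{oss}

\begin{oss}[Comparison with previous results]
For {\it scalar} equations in $\He^n$, Capogna \cite{Ca} proved the H\"older continuity of $Xu$ when $p=2$. After results for restricted ranges of $p$, such as \cite{MM, MZZ}, the full range was reached by Zhong \cite{Zh} and by Mukherjee and Zhong \cite{MZ}. These proofs test the differentiated equation with truncations or high powers of derivatives of $u$. Such test functions are not available for general systems.

For {\it systems}, the closest works are those of Capogna and Garofalo \cite{CG} in groups of step two, Shores \cite{Sh} in higher step, and F\"oglein \cite{Fo} for superquadratic growth in $\He^n$. They give regularity outside a closed null set. To our knowledge, Theorem \ref{teo:main} is new already for $p=2$. We also know of no earlier result covering the $p$-Laplace system $A(\xi)=|\xi|^{p-2}\xi$, $N\ge2$, for all $p$.

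The Sobolev regularity in Theorem \ref{teo:auto} is itself an issue when $p$ is far from $2$. The difference quotient method of Domokos \cite{Do} requires $p<4$, and the way this restriction is removed in \cite{Zh} is scalar. Finally, estimates of the form \eqref{decay} are known in the Euclidean plane, see for instance \cite{DKS}.
\end{oss}

\subsection{Structure of the proof}

Let us argue on a regular solution, and write $\xi=Xu$ and $S=A(\xi)$. There are two tasks: {\bf A.} the energy estimate \eqref{energy}, and {\bf B.} the decay estimate \eqref{decay}.

\medskip\noindent
{\bf A.} We proceed in a way that resembles the scheme by which Bousquet and Brasco \cite{BB} removed all restrictions on the ratio of the exponents of an orthotropic functional. It has its roots in the papers of Choe \cite{Ch} and of Bildhauer, Fuchs and Zhong \cite{BFZ}. In that scheme {\it each direction has its own inequality}. An integration by parts brings in an undifferentiated quantity which is already under control, so that each direction is bounded by a lower power of the others. The inequalities are then fed into one another.

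In \cite{BB} the controlled quantity is the bounded minimizer. Here it is $V$ minus a constant, and the two kinds of directions are the horizontal and the vertical ones. Ignoring the domains of integration, and with $|DV|^2=|XV|^2+|TV|^2$, we prove
\begin{align*}
\|XV\|_2^2&\lesssim \Phi^{\frac12}\,\|DV\|_2+\Phi,\\
\|TV\|_2^2&\lesssim \rho^\theta\,\|TV\|_2^{1+\theta}\,\|DV\|_2^{1-\theta}+\rho^{-10}\,\|TV\|_2^{\theta}\,\Phi^{1-\frac\theta2},
\end{align*}
where $0<\rho\le1$ is free and
\begin{equation}\label{theta}
\theta=1-\frac{|p-2|}{p}\in(0,1].
\end{equation}
The loop closes for every $p>1$, because $\theta$ is always positive.

The nonlinear test functions of \cite{BB} are scalar tools, so the second inequality needs a different argument. The term to estimate is $\int TS\cdot Tu\,X\psi$, with $\psi$ a cut-off function. We write $Tu$ as a superposition of averages of $T\xi$ over all scales, by a reproducing formula in the style of \cite{FS}. At each scale we then meet an increment of $S$ at one point times an increment of $\xi$ at another point. The degenerate weights at the two points do not cancel. Lemma \ref{lm:four} bounds their ratio by a power $1-\theta$ of the oscillation of $V$, and this leaves a convergent integral over the scales.

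\medskip\noindent
{\bf B.} The field $T$ has order $2$ and the homogeneous dimension is $4$. Thus {\it the vertical energy $\T$ is invariant under dilations}, like the Dirichlet integral in the plane. We use a form of Widman's hole filling \cite{Wi} twice. The first use shows that $\T$ is small compared with $\Phi$, unless it drops by a definite amount from one scale to the next. If $\T$ is small, $V$ is close to a function of the two variables $z$. A second hole filling, on thin vertical tubes, then shows that $\Phi$ drops. In either case a combination of $\Phi$ and $\T$ decreases by a fixed factor.

\subsection{Plan of the paper}
Section \ref{sec:prel} fixes the notation and the approximation scheme. Section \ref{sec:cacc} proves the horizontal and vertical inequalities. Sections \ref{sec:energy} and \ref{sec:decay} complete {\bf A.} and {\bf B.}, respectively. Section \ref{sec:proof} proves the results stated above and gives an application to $p$-harmonic maps. Three algebraic lemmas are collected in the Appendix.

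\section{Preliminaries}\label{sec:prel}

\subsection{The group}
The group law and the dilations are
\[
(z,t)\,(z',t')=\Big(z+z',\,t+t'+\tfrac12(x_1x_2'-x_2x_1')\Big),\qquad \delta_r(z,t)=(r z,r^2t).
\]
Lebesgue measure is invariant under left and right translations and under inversion. The norm $\|x\|=\max\{|z|,|t|^{1/2}\}$ is subadditive, so $d(x,y)=\|x^{-1}y\|$ is a distance. Its balls have measure $2\pi r^4$. The center is omitted when it is the origin, so that $B_r=\mathbb D_r\times(-r^2,r^2)$, with $\mathbb D_r$ a planar disc. The open $r$-neighborhood of a set $\Sigma$ is denoted by $\Sigma_r$.

The fields $X_1,X_2$ are left invariant. They commute with the right invariant fields
\[
Y_1=X_1+x_2\,T,\qquad Y_2=X_2-x_1\,T,\qquad T.
\]
All five fields are divergence free. We put $|DV|^2=|XV|^2+|TV|^2$; on bounded sets $|DV|$ is comparable to the Euclidean gradient. Spaces $W^{1,2}$ are always Euclidean. Mollification by left translations commutes with $X$. We use it without mention to enlarge the class of test functions.

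Every $y$ can be reached from the origin along six integral segments of $\pm X_1,\pm X_2$, of total length at most $6\|y\|$. Two segments adjust $z$, and the sides of a square adjust $t$. Integrating along the left translates of this path gives the Poincar\'e inequality
\begin{equation}\label{poincare}
\int_{B_3}|w-(w)_{B_3}|\,dx\le C\int_{B_{40}}|Xw|\,dx.
\end{equation}
Let $\Delta_gw(x)=w(gx)-w(x)$, and write $\Delta_h$ when $g=(0,h)$. The same argument gives, for $\Omega'\Subset\Omega''$ and $h$ small,
\begin{equation}\label{half}
\|\Delta_hw\|_{L^2(\Omega')}\le 4\,|h|^{\frac12}\,\|Xw\|_{L^2(\Omega'')}.
\end{equation}
The next lemma is the fractional difference quotient argument of \cite{Ca,Do}. Here $|g|$ is the Euclidean norm.

\begin{lm}\label{lm:quot}
Let $w\in HW^{1,2}_\loc(\Omega)$. Suppose that for all $\Omega'\Subset\Omega''\Subset\Omega$ there is $C$ such that
\[
\|X\Delta_gw\|_{L^2(\Omega')}\le C\,\big(\|\Delta_gw\|_{L^2(\Omega'')}+|g|\big)\qquad\mbox{for all small } g.
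\]
Then $w$ and $Xw$ belong to $W^{1,2}_\loc(\Omega)$.
\end{lm}

\begin{proof}
All norms are local $L^2$ norms. Suppose that $\|\Delta_hw\|=O(|h|^\gamma)$, with $0<\gamma<1$ and $\gamma\ne1/2$. By \eqref{half} and the assumption, $\|\Delta_h^2w\|=O(|h|^{\gamma+1/2})$. Iterating the identity $2\Delta_h=\Delta_{2h}-\Delta_h^2$, we obtain
\[
\|\Delta_hw\|=O\big(|h|^{\min\{\gamma+1/2,\,1\}}\big).
\]
By \eqref{half} we may start from $\gamma=1/4$, and two steps give the exponent $1$. Thus $Tw\in L^2_\loc$ and $w\in W^{1,2}_\loc$. The assumption now yields $\|\Delta_gXw\|=O(|g|)$. Hence $Xw$ has $L^2_\loc$ derivatives along $Y_1$, $Y_2$ and $T$.
\end{proof}

\subsection{The regularized problem}
By a {\it weight} we mean a function
\[
a(s)=\min\{\mu+s,M\}^{p-2},\qquad 0\le\mu<\infty,\quad \mu<M\le\infty.
\]
It is {\it regular} if $\mu>0$ and $M<\infty$. We set $V_a(\xi)=a(|\xi|)^{1/2}\,\xi$, which is a homeomorphism of $\R^{2N}$. A field $A=A(\xi)$ is {\it $a$-elliptic with constant $\Lambda$} if \eqref{A1} and \eqref{A2} hold with $a(|\xi|+|\zeta|)$ in place of $(\mu+|\xi|+|\zeta|)^{p-2}$.

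The symbols $\lesssim$ and $\simeq$ hide constants which depend only on $N,p,\Lambda$, and {\it never on $\mu$ or $M$}. By Lemma \ref{lm:V},
\begin{equation}\label{V}
|V_a(\xi)-V_a(\zeta)|^2\simeq a(|\xi|+|\zeta|)\,|\xi-\zeta|^2\simeq\big(A(\xi)-A(\zeta)\big)\cdot(\xi-\zeta).
\end{equation}

\begin{lm}[Approximation]\label{lm:approx}
Let $A,u,V$ be as in Theorem \ref{teo:auto}, and let $B\Subset\Omega$ be a ball. There exist regular weights $a_k$, fields $A_k$ which are $a_k$-elliptic with a constant $\Lambda'(N,p,\Lambda)$, and solutions $u_k\in HW^{1,2}(B)$ of $\dv A_k(Xu_k)=0$, such that
\[
V_{a_k}(Xu_k)\to V\quad\mbox{in } L^2(B).
\]
\end{lm}

\begin{proof}
We may assume $A(0)=0$. Let $a(s)=(\mu+s)^{p-2}$, and take $a_\varepsilon$ and $A_\varepsilon$ from Lemma \ref{lm:fields}. Let $u^\delta$ be a mollification of $u$, so that $G=Xu^\delta$ is bounded on $B$ and tends to $Xu$ in $L^p(B)$ as $\delta\to0$.

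Fix $\delta$. Since $A_\varepsilon$ is Lipschitz and strongly monotone, there is $w_\varepsilon\in HW^{1,2}_0(B)$ with $\dv A_\varepsilon(G+Xw_\varepsilon)=0$. Testing with $w_\varepsilon$ and using \eqref{V}, we get
\begin{equation}\label{Eeps}
E_\varepsilon:=\int_B|V_{a_\varepsilon}(G+Xw_\varepsilon)-V_{a_\varepsilon}(G)|^2\,dx\lesssim-\int_BA_\varepsilon(G)\cdot Xw_\varepsilon\,dx.
\end{equation}
As $\varepsilon\to0$, we have $A_\varepsilon(G)\to A(G)$ and $V_{a_\varepsilon}(G)\to V_a(G)$ uniformly. Also $|\xi|^m\lesssim1+|V_{a_\varepsilon}(\xi)|^2$ for $m=\min\{p,2\}$. So \eqref{Eeps} bounds both $\|Xw_\varepsilon\|_{L^m}$ and $E_\varepsilon$. Along a sequence, $E_\varepsilon\to E$ and $w_\varepsilon\rightharpoonup w$ in $HW^{1,m}_0(B)$.

By lower semicontinuity,
\[
\int_B|G+Xw|^p\,dx\lesssim|B|+E+\int_B|V_a(G)|^2\,dx.
\]
For $p>2$, this is obtained by using the convex functions $\xi\mapsto\int_0^{|\xi|}\min\{s,j\}^{p-2}s\,ds$, which lie below $|V_{a_\varepsilon}|^2$ when $\varepsilon\le1/j$, and then letting $j\to\infty$. Hence $\|Xw\|_{L^p}\le C\,(1+E)^{1/p}$, with $C$ independent of $\delta$.

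The extension of $w$ by zero has compact support in $\Omega$, so it is a test function for the system solved by $u$. Passing to the limit in \eqref{Eeps}, we find
\[
E\lesssim\int_B\big(A(Xu)-A(G)\big)\cdot Xw\,dx\le C\,\|A(Xu)-A(G)\|_{L^{p'}(B)}\,(1+E)^{\frac1p}.
\]
Therefore $E\to0$ as $\delta\to0$. Since also $V_a(G)\to V$ in $L^2(B)$, a diagonal sequence of the maps $u^\delta+w_\varepsilon$ has the required properties.
\end{proof}

\section{Caccioppoli-type inequalities}\label{sec:cacc}

In Sections \ref{sec:cacc}--\ref{sec:decay}, {\it the weight $a$ is regular, $A$ is $a$-elliptic, and $u\in HW^{1,2}$ solves $\dv A(Xu)=0$}. In this section the domain is $B_{40}$. We write
\[
\xi=Xu,\qquad S=A(\xi),\qquad V=V_a(\xi),
\]
and define $\Phi$ and $\T$ by \eqref{excess}.

Left translates of $u$ solve the same system. Testing the difference of the two systems with $\eta^2\Delta_gu$, where $\eta$ is a cut-off function, gives the assumption of Lemma \ref{lm:quot}. Thus $u,\xi,S,V\in W^{1,2}_\loc$, and
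\begin{equation}\label{divcurl}
X_1S_1+X_2S_2=0,\qquad X_1\xi_2-X_2\xi_1=Tu,\qquad X(Tu)=T\xi.
\end{equation}
Let $Z$ be one of $X_1,X_2,Y_1,Y_2,T$. Taking difference quotients along the integral lines of $Z$, we get almost everywhere
\begin{equation}\label{pointwise}
|ZV|^2\simeq a(|\xi|)\,|Z\xi|^2\simeq ZS\cdot Z\xi,\qquad |ZS|\lesssim a(|\xi|)\,|Z\xi|.
\end{equation}
If $Z\in\{Y_1,Y_2,T\}$, then $\dv(ZS)=0$ and $X(Zu)=Z\xi$. We test with $\psi\,(Zu-c)$, where $0\le\psi\in C_0^\infty(B_{40})$ and $c\in\R^N$. This gives
\begin{equation}\label{basic}
\int\psi\,|ZV|^2\,dx\lesssim\sum_{i=1}^2\left|\int X_i\psi\;ZS_i\cdot(Zu-c)\,dx\right|.
\end{equation}

\subsection{The horizontal directions}
Given $\xi^0\in\R^{2N}$, we set
\[
\hat\xi=\xi-\xi^0,\qquad \hat S=S-A(\xi^0),\qquad \hat V=V-V_a(\xi^0).
\]
Since $V_a$ is onto, the constant subtracted from $V$ is arbitrary.

\begin{lm}\label{lm:parts}
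For $Z\in\{X_1,X_2,Y_1,Y_2,T\}$, $\chi\in C_0^\infty(B_{40})$ and $i,j\in\{1,2\}$,
\[
\left|\int\chi\,ZS_i\cdot\hat\xi_j\,dx\right|+\left|\int\chi\,\hat S_i\cdot Z\xi_j\,dx\right|\lesssim\int\Big(|\chi|\,|\hat V|\,|ZV|+|Z\chi|\,|\hat V|^2\Big)\,dx.
\]
\end{lm}

\begin{proof}
The two integrals on the left add up to $-\int Z\chi\,\hat S_i\cdot\hat\xi_j$, and $|\hat S|\,|\hat\xi|\lesssim|\hat V|^2$. So it is enough to estimate one of them. We use \eqref{V} and \eqref{pointwise}. If $p\ge2$, then $a$ is nondecreasing and
\[
|ZS|\,|\hat\xi|\lesssim\left(\frac{a(|\xi|)}{a(|\xi|+|\xi^0|)}\right)^{\frac12}|ZV|\,|\hat V|\le|ZV|\,|\hat V|.
\]
If $p<2$, then $a$ is nonincreasing and
\[
|\hat S|\,|Z\xi|\lesssim\left(\frac{a(|\xi|+|\xi^0|)}{a(|\xi|)}\right)^{\frac12}|\hat V|\,|ZV|\le|\hat V|\,|ZV|.\qedhere
\]
\end{proof}

\begin{prop}[Horizontal inequalities]\label{prop:hor}
For $0\le\psi\in C_0^\infty(B_2)$ we have
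\begin{equation}\label{hor1}
\int\psi\,|XV|^2\,dx\lesssim\|\psi\|_{C^2}\int_{\operatorname{supp}\psi}\Big(|\hat V|\,|DV|+|\hat V|^2\Big)\,dx,
\end{equation}
and, for $l=1,2$,
\begin{equation}\label{hor2}
\int\psi\,|Y_lV|^2\,dx\lesssim\int\Big(|X\psi|\,|\hat V|\,|DV|+|Y_lX\psi|\,|\hat V|^2+|z|\,|X\psi|\,|DV|^2\Big)\,dx.
\end{equation}
\end{prop}

\begin{proof}
Set $\{v,w\}=X_1v\cdot X_2w-X_2v\cdot X_1w$. By \eqref{divcurl},
\[
X_1S\cdot X_1\xi+X_2S\cdot X_2\xi=\{\hat S_2,\xi_1\}-\{\hat S_1,\xi_2\}+(X_1\hat S_2-X_2\hat S_1)\cdot Tu.
\]
The left-hand side is comparable to $|XV|^2$. We multiply by $\psi$ and integrate. For smooth $v,w$, and by density for $v,w\in W^{1,2}_\loc$,
\[
\int\psi\,\{v,w\}\,dx=-\int v\cdot\big(\psi\,Tw+X_1\psi\,X_2w-X_2\psi\,X_1w\big)\,dx.
\]
Moreover, by \eqref{divcurl} again,
\[
\int\psi\,X_l\hat S_i\cdot Tu\,dx=-\int\hat S_i\cdot\big(\psi\,T\xi_l+X_l\psi\,(X_1\xi_2-X_2\xi_1)\big)\,dx.
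\]
Every resulting term has the form $\int\chi\,\hat S_i\cdot Z\xi_j$, with $(\chi,Z)=(\psi,T)$ or $(\chi,Z)=(X_k\psi,X_l)$. Lemma \ref{lm:parts} gives \eqref{hor1}.

For \eqref{hor2}, take $Z=Y_l$ and $c=\xi^0_l$ in \eqref{basic}, and note that
\[
Y_1u-\xi_1^0=\hat\xi_1+x_2\,Tu,\qquad Y_2u-\xi_2^0=\hat\xi_2-x_1\,Tu.
\]
The terms with $\hat\xi_l$ are estimated by Lemma \ref{lm:parts}. For the others we use $|Tu|\le2\,|X\xi|$, which by \eqref{pointwise} gives $|Y_lS|\,|Tu|\lesssim|Y_lV|\,|XV|\lesssim|DV|^2$ on $B_2$.
\end{proof}

\subsection{The vertical direction}
The following estimate is the core of the paper. Recall that $\theta$ is given by \eqref{theta}.

\begin{prop}[Vertical inequality]\label{prop:ver}
Let $0\le\psi\in C_0^\infty(B_2)$, let $\Sigma=\operatorname{supp}X\psi$ and let $0<\rho\le1$. Then
\begin{equation}\label{ver}
\begin{split}
\int\psi\,|TV|^2\,dx\lesssim\|\psi\|_{C^2}\Big(&\rho^\theta\,\|TV\|_{L^2(\Sigma_{3\rho})}^{1+\theta}\,\|DV\|_{L^2(\Sigma_{3\rho})}^{1-\theta}\\
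&+\rho^{-10}\,\|TV\|_{L^2(\Sigma_{3\rho})}^{\theta}\,\Phi(40)^{1-\frac\theta2}\Big).
\end{split}
\end{equation}
\end{prop}

\begin{proof}
By \eqref{basic}, it is enough to estimate $\int\chi\,TS_i\cdot Tu\,dx$ for $\chi=X_i\psi$ and $i=1,2$. We normalize $\|\psi\|_{C^2}=1$ and proceed in four steps.

\medskip\noindent
{\bf Step 1: decomposition into scales.}
For a kernel $k$, write $k_r=r^{-4}\,k\circ\delta_{1/r}$. Fix $0\le\varphi\in C_0^\infty(B_1)$ with integral $1$, and set
\[
k^1=x_1\varphi+X_2(2t\varphi),\qquad k^2=x_2\varphi-X_1(2t\varphi).
\]
Then $X_1k^1+X_2k^2=4\varphi+z\cdot\nabla_z\varphi+2t\,\partial_t\varphi$, and therefore $\partial_r\varphi_r=-\sum_jX_j(k_r^j)$. Define
\[
P_rw(x)=\int w(y)\,\varphi_r(x^{-1}y)\,dy.
\]
This operator commutes with $T$. By left invariance and \eqref{divcurl},
\[
\partial_rP_r(Tu)(x)=\sum_{j=1}^2\int T\xi_j(y)\,k_r^j(x^{-1}y)\,dy.
\]
This is bounded in $L^2(B_2)$ uniformly for $r\le1$, and $P_r(Tu)\to Tu$ in $L^2(B_2)$ as $r\to0$. Consequently
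\begin{equation}\label{split}
\int\chi\,TS_i\cdot Tu\,dx=J-\sum_{j=1}^2\int_0^\rho I_j(r)\,dr,
\end{equation}
where
\begin{align*}
J&=\int\chi\,TS_i\cdot TP_\rho u\,dx,\\
I_j(r)&=\iint\chi(x)\,k_r^j(x^{-1}y)\,TS_i(x)\cdot T\xi_j(y)\,dx\,dy.
\end{align*}

\medskip\noindent
{\bf Step 2: vertical oscillations.}
All vertical sections of a ball $B=B_r(x_0)$ are intervals of length $2r^2$. A {\it vertical pair} in $B$ consists of a point $x$ distributed uniformly in $B$ and a point $\tilde x$ distributed uniformly on the section through $x$. Then $\tilde x$ is uniformly distributed in $B$ as well. We denote averages over such pairs by $\langle\cdot\rangle$ and put
\[
\omega_B(w)=\big\langle|w(x)-w(\tilde x)|\big\rangle.
\]
For $h\in C_0^1(B)$, the function $Th$ has zero integral on each section. After an integration by parts we may thus subtract from $w$ its mean on each section, and we get
\begin{equation}\label{cell}
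\left|\int Tw\cdot h\,dx\right|\le|B|\,\|Th\|_{L^\infty}\,\omega_B(w).
\end{equation}
Doing this in both variables, we get for $K\in C_0^2(B\times B)$
\begin{equation}\label{cell2}
\left|\iint K(x,y)\,TS_i(x)\cdot T\xi_j(y)\,dx\,dy\right|\le|B|^2\,\|T_xT_yK\|_{L^\infty}\,\omega_B(S)\,\omega_B(\xi).
\end{equation}
We also record that
\begin{equation}\label{twopoinc}
\begin{gathered}
\big\langle|V(x)-V(\tilde x)|^2\big\rangle\lesssim\T(x_0,r),\\
\Phi(x_0,r)\lesssim\frac1{r^2}\int_{B}|XV|^2\,dx+\T(x_0,r).
\end{gathered}
\end{equation}
The first inequality follows by integrating along the sections. The second is the Euclidean Poincar\'e inequality on $B_1$, translated and dilated.

\medskip\noindent
{\bf Step 3: the small scales.}
We insert $1=\int\varphi_r(x_0^{-1}x)\,dx_0$ into $I_j(r)$. For fixed $x_0$, the kernel
\[
K(x,y)=\chi(x)\,\varphi_r(x_0^{-1}x)\,k_r^j(x^{-1}y)
\]
vanishes unless $x_0\in\Sigma_r$. It is supported in $B\times B$, where $B=B_{2r}(x_0)$, and $|T_xT_yK|\lesssim r^{-12}$. By \eqref{cell2},
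\[
|I_j(r)|\lesssim r^{-4}\int_{\Sigma_r}\omega_{B_{2r}(x_0)}(S)\;\omega_{B_{2r}(x_0)}(\xi)\,dx_0.
\]
The integrand is the average of $|S(x)-S(\tilde x)|\,|\xi(y)-\xi(\tilde y)|$ over two independent vertical pairs in $B$. We apply \eqref{four1} to the values of $\xi$ at these four points. The diameter of the four values of $V$ has mean square $\lesssim\Phi(x_0,2r)$. Thus H\"older's inequality and \eqref{twopoinc} give
\[
\omega_B(S)\,\omega_B(\xi)\lesssim\T(x_0,2r)^{\frac{1+\theta}2}\,\Phi(x_0,2r)^{\frac{1-\theta}2}.
\]
By Fubini's theorem, \eqref{twopoinc} and $r\le1$,
\[
\int_{\Sigma_r}\T(x_0,2r)\,dx_0\lesssim r^4\,\|TV\|_{L^2(\Sigma_{3r})}^2,\qquad
\int_{\Sigma_r}\Phi(x_0,2r)\,dx_0\lesssim r^2\,\|DV\|_{L^2(\Sigma_{3r})}^2.
\]
We apply H\"older's inequality in $x_0$. Since $-4+2(1+\theta)+(1-\theta)=\theta-1$, we obtain
\[
|I_j(r)|\lesssim r^{\theta-1}\,\|TV\|_{L^2(\Sigma_{3r})}^{1+\theta}\,\|DV\|_{L^2(\Sigma_{3r})}^{1-\theta}.
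\]
Integration over $0<r<\rho$ produces the first term in \eqref{ver}.

\medskip\noindent
{\bf Step 4: the scale $\rho$.}
Let $\ell$ be an affine function of $z$ alone, with $X\ell=(\xi)_{B_{40}}$ and $(u-\ell)_{B_3}=0$. Then $TP_\rho u=TP_\rho(u-\ell)$. Differentiating the kernel and using \eqref{poincare}, we get on $B_2$
\[
|TP_\rho u|+|T^2P_\rho u|\lesssim\rho^{-8}\,H,\qquad H:=\fint_{B_{40}}\fint_{B_{40}}|\xi(y)-\xi(\tilde y)|\,dy\,d\tilde y.
\]
We insert $1=\int\varphi_\rho(x_0^{-1}x)\,dx_0$ into $J$, and apply \eqref{cell} on $B_\rho(x_0)$ with $h(x)=\chi(x)\,\varphi_\rho(x_0^{-1}x)\,TP_\rho u(x)$. As $|Th|\lesssim\rho^{-14}H$, this gives
\[
|J|\lesssim\rho^{-10}\int_{\Sigma_\rho}\omega_{B_\rho(x_0)}(S)\,H\,dx_0.
\]
The integrand is again an average of $|S(x)-S(\tilde x)|\,|\xi(y)-\xi(\tilde y)|$. This time $(x,\tilde x)$ is a vertical pair in $B_\rho(x_0)$, while $y,\tilde y$ are independent and uniformly distributed in $B_{40}$. Let $O$ be the diameter of the four values of $V$. By \eqref{four2} and H\"older's inequality,
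\[
|J|\lesssim\rho^{-10}\left(\int_{\Sigma_\rho}\big\langle|V(x)-V(\tilde x)|^2\big\rangle\,dx_0\right)^{\frac\theta2}\left(\int_{\Sigma_\rho}\langle O^2\rangle\,dx_0\right)^{1-\frac\theta2}.
\]
By \eqref{twopoinc}, the first integral is $\lesssim\|TV\|^2_{L^2(\Sigma_{2\rho})}$. For the second one, we bound $O$ by the sum of the values of $|V-(V)_{B_{40}}|$ at the four points. Fubini's theorem then shows that it is $\lesssim\Phi(40)$. In view of \eqref{split}, the proof is complete.
\end{proof}

\section{Local energy estimates for the regularized problem}\label{sec:energy}

We now feed the horizontal and vertical inequalities into one another. The map $x\mapsto r^{-1}u(x_0\,\delta_rx)$ solves the same system as $u$. Its quantities $\Phi(s)$ and $\T(s)$ equal $\Phi(x_0,rs)$ and $\T(x_0,rs)$. We refer to this as {\it scaling}.

\begin{prop}\label{prop:energy}
For the regularized problem, \eqref{energy} holds on every ball contained in the domain, with $C=C(N,p,\Lambda)$.
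\end{prop}

\begin{proof}
By scaling, take $x_0=0$ and $r=40$. Set $\mathcal E(s)=\int_{B_s}|DV|^2\,dx$, which is finite for $s\le2$. Let $1\le s<s'\le2$ and $b=s'-s$. Choose $0\le\psi\in C_0^\infty(B_{s+b/2})$ with $\psi=1$ on $B_s$ and $\|\psi\|_{C^2}\lesssim b^{-2}$. If $\rho\le b/6$, then $\Sigma_{3\rho}\subset B_{s'}$. We add \eqref{hor1}, with $\hat V=V-(V)_{B_{40}}$, to \eqref{ver}. Writing $\Phi=\Phi(40)$, we get
\[
\mathcal E(s)\le \frac{C}{b^{2}}\Big(\Phi+\Phi^{\frac12}\,\mathcal E(s')^{\frac12}+\rho^\theta\,\mathcal E(s')+\rho^{-10}\,\Phi^{1-\frac\theta2}\,\mathcal E(s')^{\frac\theta2}\Big).
\]
Take $\rho=c\,b^{2/\theta}$, with $c\le1/6$ and $C\,c^\theta\le1/4$. By Young's inequality, for some $\kappa=\kappa(p)>0$,
\[
\mathcal E(s)\le\tfrac12\,\mathcal E(s')+C'\,(s'-s)^{-\kappa}\,\Phi.
\]
For a bounded function, such an inequality implies $\mathcal E(1)\le C(\kappa)\,C'\,\Phi$, see \cite[Lemma 6.1]{Gi}.
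\end{proof}

\section{A decay estimate}\label{sec:decay}

In the next two lemmas, $u$ solves the regularized problem in $B_{120}$. By Proposition \ref{prop:energy},
\begin{equation}\label{E3}
\int_{B_3}|DV|^2\,dx+\Phi(40)\lesssim\Phi(120).
\end{equation}

\begin{lm}[Hole filling in balls]\label{lm:hole1}
We have
\[
\T(1)\lesssim\big(\T(3)-\T(1)\big)^{\frac\theta2}\,\Phi(120)^{1-\frac\theta2}.
\]
\end{lm}

\begin{proof}
In \eqref{ver} take $\psi=1$ on $B_{3/2}$ and $\rho=1/6$. Then $\Sigma_{3\rho}\subset B_3\setminus B_1$. In each of the two terms we keep the factor $\|TV\|_{L^2(\Sigma_{3\rho})}^\theta$ and bound the rest by \eqref{E3}.
\end{proof}

\begin{lm}[Hole filling in tubes]\label{lm:hole2}
For every integer $m\ge1$ and $\sigma=4^{-m}$,
\[
\Phi(\sigma)\lesssim\frac1m\,\Phi(120)+\frac1{\sigma^2}\,\T(1).
\]
\end{lm}

\begin{proof}
For $s=2^{-k}$, with $k=m+1,\dots,2m$, consider
\[
U=\mathbb D_{2s}\times(-1,1),\qquad W=(\mathbb D_{2s}\setminus\mathbb D_s)\times(-1,1).
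\]
The $m$ sets $W$ are disjoint subsets of $B_1$. By \eqref{E3}, we can fix $s$ so that
\[
\int_W|DV|^2\,dx\lesssim\frac1m\,\Phi(120).
\]
Take $\hat V=V-(V)_W$. After rescaling $z$ by $s$, the Euclidean Poincar\'e inequality gives
\begin{equation}\label{tube}
\int_E|\hat V|^2\,dx\lesssim s^2\int_E|DV|^2\,dx+\T(1),\qquad\mbox{for }E=U\mbox{ and }E=W.
\end{equation}

We use \eqref{hor2} with $\psi=\eta(z)\,\zeta(t)$. Here $\eta\in C_0^\infty(\mathbb D_{2s})$ and $\zeta\in C_0^\infty((-1,1))$ are standard cut-off functions, equal to $1$ on $\mathbb D_s$ and on $I=(-\frac12,\frac12)$, respectively. The coefficient of $\partial_t$ in $X_i$ is at most $s$ on $U$, and so
\[
|X\psi|\lesssim s^{-1}\,1_W+s\,1_U,\qquad|Y_lX\psi|\lesssim s^{-2}\,1_W+1_U.
\]
Since $|\nabla_zV|\lesssim|Y_1V|+|Y_2V|+|TV|$ on $B_1$, Young's inequality and \eqref{tube} lead to
\begin{equation}\label{tube2}
\begin{split}
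\int_{\mathbb D_s\times I}|\nabla_zV|^2\,dx&\lesssim\int_W|DV|^2\,dx+s^2\int_U|DV|^2\,dx+\frac{\T(1)}{s^2}\\
&\lesssim\frac{\Phi(120)}m+\frac{\T(1)}{\sigma^2}.
\end{split}
\end{equation}
In the last line we used \eqref{E3}, $s^2\le1/m$ and $s\ge\sigma$.

Let $\overline V(z)=\int_IV(z,t)\,dt$. For almost every $z$ and $t\in I$,
\[
|V(z,t)-\overline V(z)|^2\le\int_I|TV(z,t')|^2\,dt'.
\]
We average over $B_\sigma\subset\mathbb D_s\times I$ and apply the planar Poincar\'e inequality to $\overline V$. This gives
\[
\Phi(\sigma)\lesssim\frac{\T(1)}{\sigma^2}+\fint_{\mathbb D_\sigma}\big|\overline V-(\overline V)_{\mathbb D_\sigma}\big|^2\,dz\lesssim\frac{\T(1)}{\sigma^2}+\int_{\mathbb D_\sigma\times I}|\nabla_zV|^2\,dx.
\]
The conclusion follows from \eqref{tube2}.
\end{proof}

\begin{prop}\label{prop:decay}
For the regularized problem, \eqref{decay} holds on every ball contained in the domain, with $C$ and $\alpha_0$ depending on $N,p,\Lambda$ only.
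\end{prop}

\begin{proof}
By scaling, take $x_0=0$ and $r=120$. We fix $m$ in Lemma \ref{lm:hole2} so large that
\[
\Phi(\sigma)\le\tfrac14\,\Phi(120)+C\,\T(1).
\]
By Lemma \ref{lm:hole1} and Young's inequality, there is $K=K(N,p,\Lambda)$ such that
\[
\Phi(\sigma)\le\tfrac12\,\Phi(120)+K\,\big(\T(3)-\T(1)\big).
\]
Set $\Psi(s)=\Phi(s)+K\,\T(s/40)$. By \eqref{E3}, $\Psi(120)\le C_1\,\Phi(120)$ for some $C_1\ge1$. Since $\T(\sigma/40)\le\T(1)$, we obtain
\[
\Psi(\sigma)\le\Psi(120)-\tfrac12\,\Phi(120)\le\lambda\,\Psi(120),\qquad\lambda=1-\frac1{2C_1}.
\]
Let $\tau=\sigma/120$. By scaling, $\Psi(\tau s)\le\lambda\,\Psi(s)$ for every $s\le120$. Hence $\Phi(120\,\tau^k)\le C_1\lambda^k\,\Phi(120)$ for all $k\ge0$. We define $\alpha_0$ by $\tau^{2\alpha_0}=\lambda$. Intermediate radii are handled by the inequality $\Phi(s)\le(s'/s)^4\,\Phi(s')$, valid for $s\le s'$.
\end{proof}

\section{Proofs of the main results}\label{sec:proof}

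\begin{proof}[Proof of Theorem \ref{teo:auto}]
Apply Lemma \ref{lm:approx} on $B=B_r(x_0)$. By Propositions \ref{prop:energy} and \ref{prop:decay}, the maps $V_{a_k}(Xu_k)$ satisfy \eqref{energy} and \eqref{decay} with uniform constants. They converge to $V$ in $L^2(B)$. Thus \eqref{decay} passes to the limit, and so does \eqref{energy}, by weak compactness and lower semicontinuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:main}]
We freeze the coefficients, following Campanato's method. Let $B=B_r(x_0)\Subset\Omega''$ with $r\le1$, and put $\gamma=\min\{\beta,1-4/q\}$. Constants may now depend on $q$, $\beta$ and $\|f\|_{L^q(\Omega'')}$ as well. Let $a(s)=(\mu+s)^{p-2}$ and $V=V_a(Xu)$. Observe that $(1+|\xi|)^p\simeq1+|V_a(\xi)|^2$.

By the Minty--Browder theorem, there is $v\in u+HW_0^{1,p}(B)$ such that $\dv A(x_0,Xv)=0$ in $B$. Set
\[
w=u-v,\qquad E=\fint_B|V-V_a(Xv)|^2\,dx,\qquad \mathcal M=1+\fint_B|V|^2\,dx.
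\]
The Sobolev inequality $\|w\|_{L^{4/3}}\le C\,\|Xw\|_{L^1}$ of $\He^1$ (see \cite{CDPT}) gives
\begin{equation}\label{source}
\left|\int_Bf\cdot w\,dx\right|\le C\,r^{1-\frac4q}\int_B|Xw|\,dx.
\end{equation}
We test both systems with $w$. By \eqref{V}, \eqref{A3} and \eqref{source},
\[
E\le C\,r^\gamma\fint_B(1+|Xu|)^{p-1}\,|Xw|\,dx\le C\,r^\gamma\,\mathcal M^{1-\frac1p}\,(\mathcal M+E)^{\frac1p}.
\]
This implies first $E\le C\mathcal M$, and then
\begin{equation}\label{compare}
E\le C\,r^\gamma\,\mathcal M.
\end{equation}

We apply \eqref{decay} to $v$ on $B_{r/2}(x_0)$. With \eqref{compare} and the triangle inequality, we get for $0<\tau\le1/2$
\[
\Phi(x_0,\tau r)^{\frac12}\le C\,\tau^{\alpha_0}\,\Phi(x_0,r)^{\frac12}+C'\,\tau^{-2}\,r^{\frac\gamma2}\,\mathcal M^{\frac12},
\]
where the first constant depends on $N,p,\Lambda$ only. Fix $\tau$ with $C\tau^{\alpha_0}\le1/2$, and define
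\[
r_k=\tau^kr,\qquad\phi_k=\Phi(x_0,r_k)^{\frac12},\qquad m_k=1+|(V)_{B_{r_k}(x_0)}|.
\]
Then
\[
\phi_{k+1}\le\tfrac12\,\phi_k+C\,r_k^{\gamma/2}\,(\phi_k+m_k),\qquad m_{k+1}\le m_k+\tau^{-2}\phi_k.
\]
The numbers $y_k=m_k+2\tau^{-2}\phi_k$ therefore satisfy $y_{k+1}\le(1+C\,r_k^{\gamma/2})\,y_k$, so that $y_k\le C\,y_0$. The first recursive inequality now gives $\phi_k\le C\,\tau^{k\alpha_1}y_0$, for some $\alpha_1=\alpha_1(N,p,\Lambda,\gamma)>0$.

This bound is uniform for $x_0\in\Omega'$. By Campanato's characterization, $V$ is locally H\"older continuous. By \eqref{V}, the map $V_a^{-1}$ is H\"older continuous on bounded sets, with exponent $\min\{1,2/p\}$. The conclusion for $Xu$ follows, with the stated dependence of the constants.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:smooth}]
Locally $f=X_1f_0$ with $f_0$ smooth. Absorbing $f_0$ into $A$, we may assume $f=0$. Let $Y^I$ denote a product of $|I|$ fields among $Y_1,Y_2,T$. We prove by induction on $k$ that, for $|I|\le k$, we have $Y^Iu\in HW^{1,2}_\loc$ and $Y^IXu$ is locally H\"older continuous. The exponent may depend on $k$, so it does not matter whether we use $d$ or the Euclidean distance. The case $k=0$ is Theorem \ref{teo:main}.

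Assume the claim for $k$, and let $w=Y^Iu$ with $|I|=k$. Then $w$ solves a system $\dv\mathcal A(x,Xw)=0$. For $k=0$ we take $\mathcal A=A$. For $k\ge1$, applying $Y^I$ to the system gives
\[
\mathcal A(x,\zeta)=D_\xi A(x,Xu(x))\,\zeta+G(x),
\]
where $G$ is a smooth function of $x$ and of the $Y^JXu$ with $|J|<k$. In both cases $\mathcal A$ has locally H\"older continuous first derivatives, and $D_\zeta\mathcal A$ is locally uniformly positive definite, because $\mu>0$.

The quotients $w_g=\Delta_gw/|g|$ solve $\dv(L_g\,Xw_g+G_g)=0$, with
\[
L_g=\int_0^1D_\zeta\mathcal A(gx,Xw+s\,\Delta_gXw)\,ds,\qquad G_g=\frac{\mathcal A(gx,Xw)-\mathcal A(x,Xw)}{|g|}.
\]
Locally and uniformly in $g$, the matrices $L_g$ are positive definite, and $L_g,G_g$ are bounded in a H\"older norm. Testing with $\eta^2w_g$ gives the assumption of Lemma \ref{lm:quot}. Thus $w_g$ is bounded in $HW^{1,2}_\loc$. By Theorem \ref{teo:main} with $p=2$, the maps $Xw_g$ are locally bounded in a H\"older norm. Letting $g\to0$ along the three coordinate axes proves the claim for $k+1$.

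Hence $Xu$ is smooth. So is $Tu=X_1X_2u-X_2X_1u$, and therefore so is $u$.
\end{proof}

The same comparison argument applies to right-hand sides with critical growth.

\begin{coro}\label{coro:maps}
Let $1<p<\infty$, and let $u\in HW^{1,p}_\loc(\Omega;\R^N)$ be a locally H\"older continuous solution of
\[
-\dv\big(|Xu|^{p-2}Xu\big)=f,\qquad\mbox{with }|f|\le C\,|Xu|^p.
\]
Then $Xu$ is locally H\"older continuous.
\end{coro}

\begin{proof}
Define $v$ and $w$ as in the proof of Theorem \ref{teo:main}. Testing the $k$-th equation for $v$ with $(v^k-\sup_Bu^k)_+$ and $(\inf_Bu^k-v^k)_+$ shows that $\inf_Bu^k\le v^k\le\sup_Bu^k$. Hence $|w|\le C\,r^\gamma$, where $\gamma$ is a H\"older exponent of $u$. Testing both systems with $w$ gives $E\le C\fint_B|f|\,|w|\,dx\le C\,r^\gamma\mathcal M$. This is \eqref{compare}, and the rest of the proof is unchanged.
\end{proof}

For $p>4$, the Morrey embedding shows that this corollary covers all weakly $p$-harmonic maps from $\He^1$ into a closed manifold. For the conformally invariant exponent $p=4$, it covers those into round spheres, which are H\"older continuous by a theorem of Haj\l asz and Strzelecki \cite{HS}.

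\appendix

\section{Calculus lemmas}

Let $a=m^{p-2}$ be a weight, with $m(s)=\min\{\mu+s,M\}$. We shall use that
\begin{equation}\label{mono}
1\le\frac{m(s)}{m(\sigma)}\le\frac s\sigma,\qquad\mbox{for }0<\sigma\le s.
\end{equation}

\subsection{Tools for the energy estimates}
The first lemma is standard.

\begin{lm}\label{lm:V}
For $\gamma>-1$ and $\xi\ne\zeta$,
\begin{equation}\label{segment}
\int_0^1m\big(|\zeta+\tau(\xi-\zeta)|\big)^\gamma\,d\tau\simeq m(|\xi|+|\zeta|)^\gamma,
\end{equation}
with constants depending on $\gamma$ only. Moreover, \eqref{V} holds for every $a$-elliptic field.
\end{lm}

\begin{proof}
Let $e(\tau)=|\zeta+\tau(\xi-\zeta)|/(|\xi|+|\zeta|)$. By \eqref{mono}, the ratio of the integrand to the right-hand side lies between $1$ and $e(\tau)^\gamma$. We have $|\tau-\tau_0|\le e(\tau)\le1$, with $\tau_0=|\zeta|/(|\xi|+|\zeta|)$. This gives \eqref{segment}.

The matrix $DV_a(\xi)$ is symmetric, and its eigenvalues divided by $a(|\xi|)^{1/2}$ lie between $1$ and $p/2$. Integrating along a segment and using \eqref{segment} with $\gamma=(p-2)/2$, we get the first equivalence in \eqref{V}. The second follows from the definition of $a$-ellipticity.
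\end{proof}

\begin{lm}[Four-point inequality]\label{lm:four}
Let $A$ be $a$-elliptic and let $\xi,\xi',\zeta,\zeta'\in\R^{2N}$. Set
\[
d_1=|V_a(\xi)-V_a(\xi')|,\qquad d_2=|V_a(\zeta)-V_a(\zeta')|,
\]
and let $O$ be the diameter of $\{V_a(\xi),V_a(\xi'),V_a(\zeta),V_a(\zeta')\}$. Then
\begin{align}
|A(\xi)-A(\xi')|\,|\zeta-\zeta'|&\lesssim(d_1+d_2)^{1+\theta}\,O^{1-\theta},\label{four1}\\
|A(\xi)-A(\xi')|\,|\zeta-\zeta'|&\lesssim d_1^{\theta}\,O^{2-\theta}.\label{four2}
\end{align}
\end{lm}

\begin{proof}
We may assume $d_1,d_2>0$. Let $s=|\xi|+|\xi'|$ and $\sigma=|\zeta|+|\zeta'|$. By \eqref{V},
\[
|A(\xi)-A(\xi')|\,|\zeta-\zeta'|\lesssim R\,d_1\,d_2,\qquad R=\left(\frac{a(s)}{a(\sigma)}\right)^{\frac12}.
\]
By \eqref{mono}, the function $v(s)=a(s)^{1/2}s$ is increasing and doubling. Thus $v(s)\simeq|V_a(\xi)|+|V_a(\xi')|$, and likewise for $v(\sigma)$. It follows that
\[
d_1\lesssim v(s)\lesssim v(\sigma)+O,\qquad d_2\lesssim v(\sigma)\lesssim v(s)+O.
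\]
Since $d_1,d_2\le O$, we deduce
\[
\Gamma:=\max\left\{\frac{v(s)}{v(\sigma)},\frac{v(\sigma)}{v(s)}\right\}\lesssim\frac O{\min\{d_1,d_2\}}.
\]

We claim that $R\le\Gamma^{1-\theta}$. This is clear if $R\le1$, so let $R>1$. If $p>2$, then $s>\sigma$, and \eqref{mono} gives $s/\sigma\ge R^{2/(p-2)}$. Hence
\[
\frac{v(s)}{v(\sigma)}=R\,\frac s\sigma\ge R^{\frac p{p-2}}.
\]
If $p<2$, then $\sigma>s$ and $\sigma/s\ge R^{2/(2-p)}$. Hence
\[
\frac{v(\sigma)}{v(s)}=\frac1R\,\frac\sigma s\ge R^{\frac p{2-p}}.
\]
As $1-\theta=|p-2|/p$, the claim holds in both cases. Therefore
\[
R\,d_1\,d_2\lesssim\min\{d_1,d_2\}^\theta\,\max\{d_1,d_2\}\,O^{1-\theta},
\]
which implies both \eqref{four1} and \eqref{four2}.
\end{proof}

\subsection{Tools for the approximation}
The last lemma is the usual truncation and mollification of the field.

\begin{lm}\label{lm:fields}
Let $A=A(\xi)$ satisfy \eqref{A1}, \eqref{A2} and $A(0)=0$. For $0<\varepsilon\le1/4$, let
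\[
a_\varepsilon(s)=\min\{\mu+\varepsilon+s,\,1/\varepsilon\}^{p-2}.
\]
There exist fields $A_\varepsilon$, which are $a_\varepsilon$-elliptic with a constant $\Lambda'(N,p,\Lambda)$, such that $A_\varepsilon\to A$ locally uniformly as $\varepsilon\to0$.
\end{lm}

\begin{proof}
The field $A$ is continuous, and it is locally Lipschitz away from the origin. Almost everywhere,
\[
DA(\xi)\,\zeta\cdot\zeta\gtrsim(\mu+|\xi|)^{p-2}|\zeta|^2,\qquad|DA(\xi)|\lesssim(\mu+|\xi|)^{p-2}.
\]
In particular $A\in W^{1,1}_\loc(\R^{2N})$. Let $M=1/\varepsilon$ and $\chi(s)=\min\{1,(2-s)_+\}$, and define
\[
\widetilde A(\xi)=\chi\Big(\frac{|\xi|}M\Big)\,A(\xi)+K\,M^{p-2}\Big(1-\frac M{2|\xi|}\Big)_+\,\xi.
\]
The second term vanishes for $|\xi|\le M/2$. Its differential is symmetric, with eigenvalues in $[0,KM^{p-2}]$, and these are at least $KM^{p-2}/2$ for $|\xi|\ge M$. The term in which $\chi$ is differentiated is supported in $\{M\le|\xi|\le2M\}$ and has size $\lesssim M^{p-2}$. So, for $K=K(N,p,\Lambda)$ large, $D\widetilde A$ satisfies the two bounds above with the weight $\min\{\mu+|\xi|,M\}^{p-2}$.

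Let $A_\varepsilon$ be the convolution of $\widetilde A$ with a standard mollifier of radius $\varepsilon$. The convolution of that weight is comparable to $a_\varepsilon(|\xi|)$. This is immediate if $\mu+|\xi|\ge2\varepsilon$. Otherwise both quantities are comparable to $\varepsilon^{p-2}$, because $p-2>-1$. Integrating $DA_\varepsilon$ along segments and using \eqref{segment} with $\gamma=p-2$, we see that $A_\varepsilon$ is $a_\varepsilon$-elliptic. The convergence holds because $\widetilde A=A$ on $\{|\xi|\le M/2\}$.
\end{proof}

\end{document}
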